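# Random Partitions and Lipschitz Extension with Orlicz and $\ell_p$ Norms

Claude

*Autonomous unpublished manuscript*

## Abstract

The separation modulus of a point set measures how well it can be cut at random into clusters of small diameter without separating close points. We determine its largest value over $n$-point subsets and over $\lambda$-doubling subsets of $L_p$, up to universal constants, for every $1\le p\le\infty$. Writing $h$ for $\log n$ or $\log\lambda$, the value is $h^{1/p}$ for $p\le2$ and $\min\{h,\sqrt{ph}\}$ for $p\ge2$. We also determine it for every subquadratic Orlicz norm. The main tool is a nonlinear version of the exponential embedding of Andoni et al. (2018).

As an application, every Banach-valued Lipschitz map on a $\lambda$-doubling subset of $L_p$, $p\le 2$, extends to $L_p$ with loss $O((\log\lambda)^{1/p})$. This proves a conjecture of Naor and Ren for all $1<p<2$. For $n$-point subsets of Hilbert space we obtain loss $O(\sqrt{\log n/\log\log n})$, improving the $O(\sqrt{\log n})$ bound of Lee and Naor (2005).

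## 1. Introduction

Random partitions are a basic step in approximation algorithms, in metric embeddings and in the extension of Lipschitz maps; see, e.g., (Bartal, 1996; Fakcharoenphol et al., 2004; Lee & Naor, 2005). Given a finite metric space $(U,\rho)$ and $\Delta>0$, the goal is a random partition of $U$ into parts of diameter at most $\Delta$ such that
$$\Pr(x\text{ and }y\text{ lie in different parts})\le\sigma\,\frac{\rho(x,y)}{\Delta}\qquad\text{for all }x,y\in U.\tag{1}$$
The *separation modulus* $\mathrm{SEP}(U)$ is the least $\sigma$ that works for every $\Delta$. It is $O(\log n)$ for $n$ points, and $O(\log\lambda)$ in a $\lambda$-doubling space (Gupta et al., 2003).

A companion quantity is the *extension loss* of a subset $D$ of a metric space $M$. This is the infimal $K$ such that every 1-Lipschitz map from $D$ into any Banach space has a $K$-Lipschitz extension to $M$. Lee & Naor (2005) bounded it by $O(\log\lambda)$ for $\lambda$-doubling $D$ and by $O(\log n/\log\log n)$ for $|D|\le n$.

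Subsets of $L_p$ do better. For $n$ points, both quantities are $O_p((\log n)^{1/p})$ when $1<p\le2$ (Lee & Naor, 2003; 2005) and $O(p^2\sqrt{\log n})$ when $p>2$ (Naor & Ren, 2026). Three questions remain in Section 1.2 of the latter paper. First, for doubling subsets with $p<2$ nothing better than $O(\log\lambda)$ was known, and Naor and Ren conjecture that the extension loss is $o(\log\lambda)$. Second, the known constants blow up as $p\to1$ and grow quickly as $p\to\infty$. Third, they raise the possibility that $\sqrt{\log n}$ is the true extension loss for every fixed $p\ge2$, including Hilbert space.

**Our contributions.** We address all three questions with one partition theorem, whose guarantee at a point depends on the growth of the set around that point. Table 1 compares the bounds.

*Table 1. Subsets of $L_p$. The constants in the last column are universal.*

| Problem | Range | Previous | This paper |
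|---|---|---|---|
| SEP, $n$ points | $1<p\le2$ | $\Theta_p((\log n)^{1/p})$ | $\Theta((\log n)^{1/p})$ |
| SEP, $n$ points | $2\le p\le\log n$ | $O(p^2\sqrt{\log n})$ | $\Theta(\sqrt{p\log n})$ |
| SEP and extension, doubling | $1<p<2$ | $O(\log\lambda)$ | $O((\log\lambda)^{1/p})$ |
| SEP and extension, doubling | $p\ge2$ | $O(p^2\sqrt{\log p\log\lambda})$ | $O(\sqrt{p\log\lambda})$ |
| Extension, $n$ points | $1<p\le2$ | $O_p((\log n)^{1/p})$ | $O((\log n/\log\log n)^{1/p})$ |
| Extension, $n$ points | $p\ge2$ | $O(p^2\sqrt{\log n})$ | $O(\sqrt{p\log n/\log\log n})$ |

The results fall into four groups.

1. We find the worst separation modulus of finite and of doubling subsets, for every $L_p$ and every subquadratic Orlicz norm (Theorem 11).
2. We prove the conjecture of Naor and Ren for every $1<p<2$ (Theorem 12). Its endpoint $p=1$ remains open.
3. We improve the extension loss of $n$-point subsets of $L_p$ for every $1<p<\infty$. In particular, it is $o(\sqrt{\log n})$ for every fixed $p\geq2$, which answers the third question negatively (Theorem 12).
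4. We embed $n$ points of $L_p$, for fixed $1<p<\infty$, into random ultrametrics with expected distortion $o(\log n)$ whenever the aspect ratio is $n^{o(1)}$ (Theorem 13).

**Technical discussion.** We outline the three steps of the proof.

*Exponential embedding with a window.* Andoni et al. (2018), building on Andoni et al. (2017), embed an Orlicz norm $\|\cdot\|_G$ into $\ell_2$ by dividing coordinate $i$ by a random variable $u_i$ with CDF $1-e^{-G(t)}$. Contraction is controlled through the largest rescaled coordinate. Dilation is controlled by normalizing the vector to the unit sphere, where the norm condition becomes a sum over coordinates. We use both ideas.

Their map is linear, and its dilation has a heavy tail. For $G(t)=t$ the expected dilation is infinite. We therefore work inside one ball and let coordinate $i$ react only while $|x_i|/u_i$ lies between 1 and 4. This window keeps the contraction bound and gives the optimal expected dilation.

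*From the embedding to a partition.* A doubling set can have arbitrarily many points in a ball, so a union bound over its points is unavailable. Instead, we add Gaussian noise to the image of $x$ and decode it to a point of a net. For each $x$ this returns a nearby net point with probability at least $1/2$. We discard the wrong answers with a Lipschitz cutoff and round what remains. For $p>2$, a random walk argument replaces this step.

*Local growth.* We halve the diameter repeatedly, as in the induction on scales of Naor & Ren (2026) and Krauthgamer et al. (2025). Before each halving we sort the points by the growth of the set around them. The logarithms of the growth ratios telescope across scales. Averaging over about $\log\log n$ scales, a device of Fakcharoenphol et al. (2003) and Lee & Naor (2005), then replaces $\log n$ by $\log n/\log\log n$.

## 2. Notations and preliminaries

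Logarithms are natural unless a base is shown, $(t)_+=\max\{t,0\}$, and $B(x,r)$ is a closed ball. A metric space is $\lambda$-doubling if each of its balls is covered by $\lambda$ of its balls of half the radius.

**Definition 1 (Orlicz norm).** Let $G$ be even and convex, with $G(0)=0$, $G(1)=1$ and $G(t)>0$ for $t>0$. The space $\ell_G$ consists of the finitely supported sequences, with $\|x\|_G=\inf\{\alpha>0:\sum_iG(x_i/\alpha)\le1\}$. We call $G$ *subquadratic* if there is $C_G\ge1$ with $G(t)/G(s)\le C_G(t/s)^2$ for all $0<s<t$. For $h\ge1$ let
$$\varphi_G(h)=\sup_{0<s\le1}\frac{G^{-1}(s)}{G^{-1}(s/h)},$$
where $G^{-1}$ is the inverse on $[0,\infty)$.

This class contains all the functions treated by Andoni et al. (2018), including the normalized Huber loss. For $G(t)=|t|^p$ with $1\le p\le2$, we have $C_G=1$ and $\varphi_G(h)=h^{1/p}$.

**Fact 2.** Let $G$ be subquadratic.

1. $\varphi_G$ is nondecreasing, $\varphi_G(h)\ge\sqrt{h/C_G}$, and $\varphi_G(th)\le t\varphi_G(h)$ for $t\ge1$.
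2. $G(t/\varphi_G(h))\le G(t)/h$ for $|t|\le1$.
3. $zG(w)\le G(zw)$ for $z\ge1$, and $z^2G(w)\le C_GG(zw)$ for $0\le z\le1$.

We isolate the problem of halving the diameter once.

**Definition 3 (Splittable space).** Let $0<\varepsilon\le1$. Let $S:[1,\infty)\to[1,\infty)$ be nondecreasing, with $S(h)\ge\sqrt h$ and $S(th)\le tS(h)$ for $t\ge1$. A metric space $(M,\rho)$ is *$(S,\varepsilon)$-splittable* if the following holds for all $R>0$ and $h\ge1$. Suppose that a finite set $U\subset M$ has diameter at most $R$ and is covered by at most $e^h$ sets of diameter at most $\varepsilon R$. Then $U$ has a random partition into parts of diameter at most $R/2$ that separates each pair $x,y$ with probability at most $S(h)\rho(x,y)/R$.

The next lemma uses the correlated rounding of Kleinberg & Tardos (2002).

**Lemma 4.** Let $U,N\subset M$ be finite. Suppose that each $x\in U$ has a probability vector $\nu_x$ on $N$, with $\nu_x(B(x,1/8))\ge1/2$ and $\|\nu_x-\nu_y\|_1\le\sigma\rho(x,y)$. Then $U$ has a random partition into parts of diameter at most $1/2$ that separates $x,y$ with probability at most $(2\sigma+16)\rho(x,y)$.

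Complete proofs of all statements are in the appendix.

## 3. Partitions for Orlicz norm using exponential random variables

Fix a subquadratic $G$ and an integer $m\ge1$. Let $u_{ij}$, for $i\in[d]$ and $j\in[m]$, be independent with CDF $1-e^{-G(t)}$. Define $\Psi:\mathbb R^d\to\mathbb R^{dm}$ by
$$\Psi(x)_{ij}=\psi(x_i/u_{ij}),\qquad \psi(t)=\operatorname{sign}(t)\min\{3,(|t|-1)_+\}.$$
The function $\psi$ has slope 1 when $1<|t|<4$ and is constant elsewhere.

### 3.1 Dilation bound

**Theorem 5.** If $\|x\|_G,\|y\|_G\le1$, then
$$\mathbf E\|\Psi(x)-\Psi(y)\|_2\le8\sqrt{C_G}\,\varphi_G(m)\|x-y\|_G,\qquad \mathbf E\|\Psi(x)-\Psi(y)\|_2^2\le48m\|x-y\|_G.$$

**Proof sketch:** Differentiate along the segment from $y$ to $x$. At a point $w$, an entry with index $i$ is in the window with probability at most $G(w_i)$, and then its derivative is at most $4|x_i-y_i|/|w_i|$. We bound the small derivatives in $\ell_2$ and the large ones in $\ell_1$.

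### 3.2 Contraction bound

Let $q=2^{-15}/C_G$.

**Theorem 6.** If $\|x\|_G,\|y\|_G\le1$ and $\|x-y\|_G\ge1/8$, then with probability at least $1-e^{-qm/8}$,
$$\|\Psi(x)-\Psi(y)\|_2^2\ge qm/512.$$

**Proof sketch:** A constant part of the norm of $x-y$ lies on coordinates where $|x_i-y_i|$ is comparable to $\max\{|x_i|,|y_i|\}$. For each $j$, one of these coordinates falls in the window with probability at least $q$.

### 3.3 Putting it all together

**Theorem 7.** If $G$ is subquadratic, then $\ell_G$ is $(C\varphi_G,\varepsilon)$-splittable, where $C$ and $\varepsilon$ depend only on $C_G$.

**Proof sketch:** Take $m=\Theta(h/q)$. Let $\nu_x$ be the law of the net point whose image is closest to $\Psi(x)+\gamma$, where $\gamma$ is a standard Gaussian vector. Theorems 5 and 6 verify the hypotheses of Lemma 4.

For $p>2$ we use Markov type (Ball, 1992). A space has *Markov type 2 with constant $K\geq 1$* if every stationary reversible Markov chain $(Z_k)$ on a finite subset satisfies $\mathbf E\rho(Z_k,Z_0)^2\le K^2k\,\mathbf E\rho(Z_1,Z_0)^2$ for all $k$. For $2\le p<\infty$, the space $L_p$ has this property with $K=4\sqrt{p-1}$ (Naor et al., 2006).

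**Theorem 8.** Every metric space is $(272h,1/16)$-splittable. A space of Markov type 2 with constant $K$ is $(92K\sqrt h,1/4)$-splittable.

Define the *profile* of a space by
$$s_{\ell_G}(h)=\varphi_G(h),\qquad s_{L_p}(h)=\begin{cases}h^{1/p}&1\le p\le2,\\ \min\{h,\sqrt{ph}\}&2<p\le\infty.\end{cases}$$
Finite subsets of $L_p$ embed isometrically into $\ell_p^d$ (Ball, 1990). So each of these spaces $X$ is $(Cs_X,\varepsilon)$-splittable. The constants $C,\varepsilon$ are universal for $L_p$ and depend only on $C_G$ for $\ell_G$.

For the rest of the paper, $M$ is $(S,\varepsilon)$-splittable, and $\eta$ is the largest power of two that is at most $\varepsilon/6$. For a set $N\subset M$ with finitely many points in each ball, let
$$g(x,R)=1+\log\frac{|N\cap B(x,2R)|}{|N\cap B(x,\eta R)|},\qquad \sigma(x,\Delta)=\sum_{j\ge1}2^{-j}S\big(g(x,2^j\Delta)\big).$$
We can now state the full partition theorem.

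**Theorem 9.** Let $U\subset M$ be finite, with $\rho(x,N)\le\eta\Delta$ for all $x\in U$. There are nested random partitions $P_0,P_1,\dots$ of $U$ with the following properties.

- The parts of $P_j$ have diameter at most $2^j\Delta$, and $P_j=\{U\}$ once $2^j\Delta\ge\operatorname{diam}U$.
- For $j\ge1$ and $R=2^j\Delta$, the probability that $P_{j-1}$ separates $x,y$ while $P_j$ does not is at most $(5/\eta)\,S(g(x,R))\rho(x,y)/R$.

In particular, $P_0$ separates $x,y$ with probability at most $(5/\eta)\,\sigma(x,\Delta)\rho(x,y)/\Delta$.

The applications use two bounds on the growth.

**Lemma 10.**

1. Let $N$ be a maximal subset of a $\lambda$-doubling set with pairwise distances greater than $\eta\Delta/2$. If $\rho(x,N)\le\eta\Delta$, then $\sigma(x,\Delta)=O_\varepsilon(S(1+\log\lambda))$.
2. Let $|N|\le n$, and let $R_1,\dots,R_J$ be distinct powers of two with $\eta R_i\ge\rho(x,N)$. Then $\sum_iS(g(x,R_i))=O_\varepsilon\big(J\cdot S(1+\tfrac{\log n}{J})\big)$.

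## 4. Applications

### 4.1 The optimal separation modulus

**Theorem 11.** Let $X$ be $L_p$ with $1\le p\le\infty$, or $\ell_G$ with $G$ subquadratic, and let $n\ge2$ be an integer. Every finite subset of an $n$-doubling subset of $X$ has separation modulus $O(s_X(1+\log n))$. Some subset of $X$ with at most $n$ points has separation modulus $\Omega(s_X(1+\log n))$. The constants are universal for $L_p$ and depend only on $C_G$ for $\ell_G$.

A set of $n$ points is $n$-doubling, so this settles both the finite and the doubling problem.

### 4.2 Lipschitz extension

**Theorem 12.** Let $D\subset M$ be nonempty, let $Z$ be a Banach space, and let $f:D\to Z$ be 1-Lipschitz. Then $f$ has an extension $F:M\to Z$ with Lipschitz constant

1. $O_\varepsilon(S(1+\log\lambda))$, if $D$ is $\lambda$-doubling;
2. $O_\varepsilon(S(\log n/\log\log n))$, if $|D|\le n$ and $n\ge16$.

**Proof sketch:** Theorem 9 gives an approximate extension $F_k$ at each scale $2^k$. At a point $x$ we average $F_k(x)$ over $J$ scales just above $\rho(x,D)$. Using the larger scales costs $O_\varepsilon(2^J)$, and Lemma 10 bounds the remaining cost.

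Taking $M=L_p$ gives the extension bounds in Table 1. They beat the bound $\log n/\log\log n$ for general metrics when $p\le2$ and $(p-1)\log\log n\to\infty$, and when $2\le p=o(\log n/\log\log n)$.

### 4.3 Embeddings into random ultrametrics

**Theorem 13.** Let $U\subset M$ have $n\ge2$ points, let $\Phi$ be the ratio of its largest to its smallest distance, and let $L=1+\lceil\log_2\Phi\rceil$. There is a random ultrametric $T\ge\rho$ on $U$ with
$$\mathbf E\,T(x,y)=O_\varepsilon\Big(L\cdot S\big(1+\tfrac{\log n}{L}\big)\Big)\rho(x,y).$$

In Hilbert space with $2\le\Phi\le n$, the expected distortion is $O(\sqrt{\log n\log\Phi})$. The bound for general metrics is $O(\log n)$ (Fakcharoenphol et al., 2004).

## 5. Conclusion and Future Work

We determined the separation modulus of finite and doubling subsets of $L_p$ and of subquadratic Orlicz spaces, and derived improved extension theorems. Two questions are left open. i) We do not prove the case $p=1$ of the conjecture of Naor and Ren. By Theorem 11 the separation modulus there is $\Theta(\log\lambda)$, so a better bound on it cannot help. ii) We do not know whether the extension bounds are tight. For $n$ points of Hilbert space, the best lower bound we know is $\Omega((\log n/\log\log n)^{1/4})$; see (Naor & Ren, 2026).

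## References

- Andoni, A., Lin, C., Sheng, Y., Zhong, P., and Zhong, R. Subspace embedding and linear regression with Orlicz norm. *ICML*, 2018.
- Andoni, A., Nguyen, H. L., Nikolov, A., Razenshteyn, I., and Waingarten, E. Approximate near neighbors for general symmetric norms. *STOC*, 2017.
- Arora, S., Barak, B., and Steurer, D. Subexponential algorithms for unique games and related problems. *FOCS*, 2010.
- Ball, K. Isometric embedding in $l_p$-spaces. *European J. Combin.*, 1990.
- Ball, K. Markov chains, Riesz transforms and Lipschitz maps. *GAFA*, 1992.
- Bartal, Y. Probabilistic approximation of metric spaces and its algorithmic applications. *FOCS*, 1996.
- Benjamini, I., Duminil-Copin, H., Kozma, G., and Yadin, A. Disorder, entropy and harmonic functions. *Ann. Probab.*, 2015.
- Calinescu, G., Karloff, H., and Rabani, Y. Approximation algorithms for the 0-extension problem. *SODA*, 2001.
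- Charikar, M., Chekuri, C., Goel, A., Guha, S., and Plotkin, S. Approximating a finite metric by a small number of tree metrics. *FOCS*, 1998.
- Fakcharoenphol, J., Harrelson, C., Rao, S., and Talwar, K. An improved approximation algorithm for the 0-extension problem. *SODA*, 2003.
- Fakcharoenphol, J., Rao, S., and Talwar, K. A tight bound on approximating arbitrary metrics by tree metrics. *JCSS*, 2004.
- Gupta, A., Krauthgamer, R., and Lee, J. R. Bounded geometries, fractals, and low-distortion embeddings. *FOCS*, 2003.
- Hitczenko, P. Domination inequality for martingale transforms of a Rademacher sequence. *Israel J. Math.*, 1993.
- Kleinberg, J. and Tardos, É. Approximation algorithms for classification problems with pairwise relationships. *JACM*, 2002.
- Krauthgamer, R., Petruschka, N., and Sapir, S. The power of recursive embeddings for $\ell_p$ metrics. *FOCS*, 2025.
- Lee, J. R. and Naor, A. Metric decomposition, smooth measures, and clustering. Manuscript, 2003.
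- Lee, J. R. and Naor, A. Extending Lipschitz functions via random metric partitions. *Invent. Math.*, 2005.
- Marcus, M. B. and Pisier, G. Characterizations of almost surely continuous $p$-stable random Fourier series and strongly stationary processes. *Acta Math.*, 1984.
- Naor, A., Peres, Y., Schramm, O., and Sheffield, S. Markov chains in smooth Banach spaces and Gromov-hyperbolic metric spaces. *Duke Math. J.*, 2006.
- Naor, A. and Ren, K. Euclidean embedding, randomized clustering, and Lipschitz extension for finite and doubling subsets of $L_p$ when $p>2$. *Ars Inveniendi Analytica*, 2026. arXiv:2502.10543.

## A. Related Works

Charikar et al. (1998) constructed separating partitions of Euclidean space. For $1<p<2$, Lee and Naor reduce to that case through a random linear map of Marcus & Pisier (1984), which is the source of their large constant near $p=1$. Our map $\Psi$ takes its place. Like the Mazur map used by Naor & Ren (2026) and Krauthgamer et al. (2025), it is useful only inside a ball.

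For general metrics, partitions controlled by local growth come from (Calinescu et al., 2001; Fakcharoenphol et al., 2003; 2004). Theorem 9 is their analogue with $S(g)$ in place of $g$. The proof of Theorem 12 follows the scheme of Lee & Naor (2005).

The proof of Theorem 8 combines two known ideas. Random walks find small sets of low expansion (Arora et al., 2010), and entropy increments control the gradient of the heat kernel (Benjamini et al., 2015).

## B. Proof of Fact 2

The function $G^{-1}$ is increasing and concave and vanishes at 0. So $\varphi_G$ is nondecreasing and $G^{-1}(s/(th))\ge G^{-1}(s/h)/t$, which gives $\varphi_G(th)\le t\varphi_G(h)$. For $r=G^{-1}(1/h)$ we have $h=G(1)/G(r)\le C_G/r^2$, and taking $s=1$ gives $\varphi_G(h)\ge1/r\geq\sqrt{h/C_G}$.

Part 2 follows by taking $s=G(t)$ in the definition of $\varphi_G$. The two inequalities in part 3 follow from convexity and from subquadratic growth. ∎

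## C. Proof of Lemma 4

Let $w_x(c)=\nu_x(c)\min\{1,(2-8\rho(x,c))_+\}$. Then $\sum_cw_x(c)\ge1/2$ and $\|w_x-w_y\|_1\le(\sigma+8)\rho(x,y)$.

Draw independent uniform pairs $(c_t,s_t)\in N\times[0,1]$ for $t=1,2,\dots$. Say that $x$ *accepts* $t$ if $s_t<w_x(c_t)$. Assign $x$ to $c_t$ for the first $t$ that it accepts. Then $\rho(x,c_t)<1/4$, so the parts have diameter at most $1/2$.

Consider the first index accepted by at least one of $x,y$. They can be separated only if exactly one of them accepts it. This has probability
$$\frac{\|w_x-w_y\|_1}{\sum_c\max\{w_x(c),w_y(c)\}}\le(2\sigma+16)\rho(x,y).\qquad∎$$

## D. Proof of Theorem 5

Let $\delta=x-y$, $r=\|\delta\|_G>0$ and $\varphi=\varphi_G(m)$. Then $\sum_iG(\delta_i/r)=1$, so $|\delta_i|\le r$. For $s\in[0,1]$, the point $w=y+s\delta$ satisfies $\sum_iG(w_i)\le1$. We have $\Psi(x)-\Psi(y)=\int_0^1Y(s)\,ds$, where
$$Y_{ij}=\frac{\delta_i}{u_{ij}}\chi_{ij},\qquad \chi_{ij}=\mathbf 1\big[1<|w_i|/u_{ij}<4\big].$$
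Fix $s$. Coordinates with $w_i=0$ contribute nothing, and we omit them. For the others,
$$|Y_{ij}|\le\frac{4|\delta_i|}{|w_i|}\chi_{ij},\qquad \mathbf E\chi_{ij}\le\Pr(u_{ij}<|w_i|)\le G(w_i).$$

Put $z_i=|\delta_i|/(\varphi r|w_i|)$. By Fact 2(2), $m\sum_iG(z_iw_i)\le\sum_iG(\delta_i/r)=1$. We bound the entries with $z_i\le1$ in $\ell_2$, using Jensen's inequality, and the others in $\ell_1$. By Fact 2(3),
$$\mathbf E\|Y\|_2\le4\varphi r\Big[\Big(m\sum_{z_i\le1}z_i^2G(w_i)\Big)^{1/2}+m\sum_{z_i>1}z_iG(w_i)\Big]\le4\varphi r(\sqrt{C_G}+1).$$
Integrating over $s$ gives the first bound.

For the second, put $v_i=|\delta_i|/(r|w_i|)$. Considering the cases $v_i\le1$ and $v_i>1$ shows that $v_iG(w_i)\le G(w_i)+G(\delta_i/r)$. Therefore
$$\mathbf E\|Y\|_1\le4mr\sum_iv_iG(w_i)\le8mr.$$
Every entry of $\Psi(x)-\Psi(y)$ is at most 6 in absolute value. Hence $\mathbf E\|\Psi(x)-\Psi(y)\|_2^2\le6\cdot8mr$. ∎

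## E. Proof of Theorem 6

Let $\delta=x-y$, $t_i=\max\{|x_i|,|y_i|\}\le1$ and $I=\{i:|\delta_i|\ge t_i/32>0\}$. The restriction of $\delta$ to the complement of $I$ has norm at most $(\|x\|_G+\|y\|_G)/32\le1/16$. So its restriction to $I$ has norm at least $1/16$, that is, $\sum_{i\in I}G(16\delta_i)\ge1$. Since $|\delta_i|\le2t_i$, subquadratic growth gives
$$\sum_{i\in I}G(t_i/2)\ge\sum_{i\in I}G(\delta_i/4)\ge2^{-12}/C_G.$$

Call $(i,j)$ a *hit* if $i\in I$ and $t_i/4\le u_{ij}\le t_i/2$. For a hit, assume by symmetry that $x_i=t_i$. Then $x_i/u_{ij}\in[2,4]$ and $y_i/u_{ij}\le x_i/u_{ij}-1/16$. It follows that $\Psi(x)_{ij}-\Psi(y)_{ij}\ge1/16$.

By convexity, $G(t_i/4)\le G(t_i/2)/2$ and $G(t_i/2)\le1/2$. So for $i\in I$ the probability of a hit is
$$e^{-G(t_i/4)}-e^{-G(t_i/2)}\ge e^{-1/2}\big(G(t_i/2)-G(t_i/4)\big)\ge G(t_i/2)/4.$$
Thus each $j$ has a hit with probability at least $1-\exp(-2^{-14}/C_G)\ge q$, independently over $j$. By the Chernoff bound, at least $qm/2$ values of $j$ have a hit, except with probability $e^{-qm/8}$. Each of them contributes at least $1/256$ to the squared distance. ∎

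## F. Proof of Theorem 7

Set $\varepsilon=2^{-19}q$, $m=\lceil2^{16}h/q\rceil$ and $\theta^2=qm/512$. Let $U$ be as in Definition 3. After scaling and translating, $R=1$ and $0\in U$. So $U$ lies in the unit ball of $(\mathbb R^d,\|\cdot\|_G)$ for some $d$. Choose $N\subset U$ with $|N|\le e^h$ such that every point of $U$ is within $\varepsilon$ of $N$.

Let $\gamma$ be a standard Gaussian vector in $\mathbb R^{dm}$, independent of $\Psi$. Let $\nu_x$ be the law, over both $\Psi$ and $\gamma$, of the point $c\in N$ that minimizes $\|\Psi(c)-\Psi(x)-\gamma\|_2$. Ties are broken in a fixed order.

*The laws are Lipschitz.* For fixed $\Psi$, the output is a fixed function of $\Psi(x)+\gamma$. The $L_1$ distance between the densities of $a+\gamma$ and $b+\gamma$ is at most $\|a-b\|_2$. By Theorem 5,
$$\|\nu_x-\nu_y\|_1\le\mathbf E\|\Psi(x)-\Psi(y)\|_2\le8\sqrt{C_G}\,\varphi_G(m)\|x-y\|_G.$$

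*The output is usually close.* Fix $x$. Choose $c_0\in N$ within $\varepsilon$ of $x$, and let $a=\Psi(c_0)-\Psi(x)$. By the second bound of Theorem 5 and Markov's inequality,
$$\Pr(\|a\|_2>\theta/2)\le192m\varepsilon/\theta^2\le1/4.$$
Now let $c\in N$ satisfy $\|c-x\|_G>1/8$, and let $b=\Psi(c)-\Psi(x)$. By Theorem 6, $\|b\|_2\ge\theta$ except with probability $e^{-qm/8}\le e^{-4h}$.

Suppose that $\|a\|_2\le\theta/2$ and $\|b\|_2\ge\theta$. The output can be $c$ only if
$$2\langle\gamma,b-a\rangle\ge\|b\|_2^2-\|a\|_2^2\ge\tfrac\theta2\|b-a\|_2.$$
This has probability at most $e^{-\theta^2/32}\le e^{-4h}$ over $\gamma$. A union bound over $c$ gives
$$\nu_x(B(x,1/8))\ge1-\tfrac14-2e^{-3h}\ge\tfrac12.$$

Finally, apply Lemma 4. By Fact 2(1), $\varphi_G(m)\le2^{17}\varphi_G(h)/q$, and $C\varphi_G$ satisfies the conditions on $S$ once $C\ge\sqrt{C_G}$. ∎

## G. Proof of Theorem 8

Rescale so that $R=1$.

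**General metrics.** Choose a set $N$ of at most $e^h$ points such that every point of $U$ is within $1/16$ of $N$. Let $\nu_x(c)$ be proportional to $e^{-32h\rho(x,c)}$. The mass outside $B(x,1/8)$ is at most $e^he^{-4h}/e^{-2h}\le1/2$. Also $\nu_y\ge e^{-64h\rho(x,y)}\nu_x$, so $\|\nu_x-\nu_y\|_1\le128h\rho(x,y)$. Lemma 4 gives the claim.

**Markov type 2.** By the minimax theorem, it suffices to prove the following. For any weights $a_{xy}\ge0$ on the unordered pairs of $U$, some partition into parts of diameter at most $1/2$ separates pairs of total weight at most $92K\sqrt h\sum_{\{x,y\}}a_{xy}\rho(x,y)$. There are finitely many partitions, so by continuity we may assume that all weights are positive.

We claim that every nonempty $W\subset U$ has a nonempty subset $T$ of diameter at most $1/2$ with
$$\sum_{x\in T,\,y\in W\setminus T}a_{xy}\le46K\sqrt h\,\pi(T),\qquad\text{where }\pi(x)=\sum_{y\in W\setminus\{x\}}a_{xy}\rho(x,y).\tag{2}$$
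Given the claim, start from $W=U$ and remove such sets repeatedly. A pair contributes to the right side of (2) only when its first endpoint is removed, and then at most twice. This gives the desired partition.

To prove (2), assume $|W|\ge2$, and scale the weights so that $\pi$ is a probability measure. Put $c_{xy}=a_{xy}/\rho(x,y)$, so that $\sum_{\{x,y\}}c_{xy}\rho(x,y)^2=1/2$. Define
$$\mathcal E(f,f')=\sum_{\{x,y\}}c_{xy}(f(x)-f(y))(f'(x)-f'(y)),\qquad \mathcal E(f)=\mathcal E(f,f).$$
Let $(X_t)$ be the stationary continuous-time chain that jumps from $x$ to $y$ at rate $c_{xy}/\pi(x)$. It is reversible with respect to $\pi$. Let $\mathcal L$ be its generator. Applying Markov type to $k$ steps of $I+(t/k)\mathcal L$ and letting $k\to\infty$ gives
$$\mathbf E\rho(X_t,X_0)^2\le K^2t.\tag{3}$$

Partition $W$ into at most $e^h$ nonempty cells $A_i$ of diameter at most $1/4$. Let $p_i(t,x)=\Pr(X_t\in A_i\mid X_0=x)$, which is positive for $t>0$. The entropy
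$$H(t)=-\sum_i\sum_x\pi(x)\,p_i(t,x)\log p_i(t,x)$$
is continuous and lies in $[0,h]$. For $t>0$,
$$H'(t)=\sum_i\mathcal E(p_i,\log p_i)\ge4\sum_i\mathcal E(\sqrt{p_i}),$$
because $(\alpha-\beta)(\log\alpha-\log\beta)\ge4(\sqrt\alpha-\sqrt\beta)^2$. By the mean value theorem, some $0<t<1/(512K^2)$ satisfies $\sum_i\mathcal E(\sqrt{p_i})\le128K^2h$. Fix this $t$.

Let $f_i=\chi_i\sqrt{p_i}$, where $\chi_i(x)=\min\{1,(2-16\rho(x,A_i))_+\}$. The support of $f_i$ has diameter at most $1/2$. Write $\|\cdot\|$ for the $L_2(\pi)$ norm. By (3),
$$\sum_i\|f_i\|^2\ge\Pr\big(\rho(X_t,X_0)\le1/16\big)\ge1/2.$$
Each $\chi_i$ is 16-Lipschitz and bounded by 1, and $\sum_ip_i=1$. Therefore
$$\sum_i\mathcal E(f_i)\le2\sum_i\mathcal E(\sqrt{p_i})+512\sum_{\{x,y\}}c_{xy}\rho(x,y)^2\le512K^2h.$$
So some $f=f_i\ne0$ has $\mathcal E(f)\le1024K^2h\|f\|^2$. By Cauchy–Schwarz,
$$\sum_{\{x,y\}}a_{xy}|f(x)^2-f(y)^2|\le\sqrt{\mathcal E(f)}\,\Big(\sum_{\{x,y\}}a_{xy}\rho(x,y)(f(x)+f(y))^2\Big)^{1/2}\le46K\sqrt h\,\|f\|^2.$$
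The two ends of this chain are the integrals over $s>0$ of the two sides of (2) for $T=\{f^2>s\}$. Hence some nonempty level set satisfies (2). ∎

## H. Proof of Theorem 9

We construct the partitions from coarse to fine. It suffices to split one part $W$ of diameter at most $R=2^j\Delta$, where $j\ge1$. Write $g(x)=g(x,R)$.

For $k\ge0$, let $V_k=\{y\in W:g(y)\le2^k\}$. Draw $r$ uniformly from $[0,\eta R]$. The *class* of $x\in W$ is the least $k$ with $\rho(x,V_k)\le r$. It is at most $k(x)=\lceil\log_2g(x)\rceil$.

If $x$ and $y$ have different classes, then $r$ lies between $\rho(x,V_k)$ and $\rho(y,V_k)$ for some $k\le k(x)$. This has probability at most
$$\frac{(k(x)+1)\rho(x,y)}{\eta R}\le\frac{3\sqrt{g(x)}\,\rho(x,y)}{\eta R}\le\frac{3S(g(x))\rho(x,y)}{\eta R}.$$

Next we cover class $k$. Let $Y$ be a maximal subset of $V_k$ with pairwise distances greater than $2\eta R$. The balls $B(y,\eta R)$, $y\in Y$, are disjoint, and their union lies in $B(y,2R)$ for each $y\in Y$. Since $g(y)\le2^k$, each ball contains at least an $e^{-2^k}$ fraction of the points of $N$ in the union. So $|Y|\le e^{2^k}$.

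Class $k$ is covered by the balls $B(y,3\eta R)$, $y\in Y$, which have diameter at most $\varepsilon R$. Conditionally on $r$, split class $k$ using Definition 3 with $h=2^k$. If $x$ has class $k$, then $2^k\le2g(x)$. So this step separates $x$ from a point $y$ of the same class with probability at most $2S(g(x))\rho(x,y)/R$. Adding the two probabilities proves the bound for one level, and summing over $j$ proves the bound for $P_0$. ∎

## I. Proof of Lemma 10

1. The set $N\cap B(x,2^{j+1}\Delta)$ lies in a ball of radius $2^{j+2}\Delta$ of the doubling set. Put $i=j+4+\log_2(1/\eta)$. This ball is covered by $\lambda^i$ balls of radius $\eta\Delta/4$, each containing at most one point of $N$. So $g(x,2^j\Delta)\le i(1+\log\lambda)$, and $S(g(x,2^j\Delta))\le iS(1+\log\lambda)$. Multiply by $2^{-j}$ and sum.

2. Let $b=\log_2(2/\eta)$. Each $g(x,R_i)-1$ is a sum of $b$ consecutive increments of the nondecreasing sequence $k\mapsto\log|N\cap B(x,2^k)|$, taken where the balls contain a point of $N$. Each increment is used at most $b$ times. So $\sum_ig(x,R_i)\le J+b\log n\le bJH$, where $H=1+(\log n)/J$. Since $S(g)\le S(H)(1+g/H)$, the sum in question is at most $(1+b)JS(H)$. ∎

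## J. Proof of Theorem 11

The upper bound follows from Theorem 9 and Lemma 10(1).

For the lower bound, let $k=\lfloor\log_2n\rfloor$ and $w_0=\lceil k/4\rceil$. Suppose that $\{0,1\}^k$ is placed in $X$ so that points at Hamming distance $w$ are at distance $\tau(w)$, where $\tau$ is nondecreasing and $\tau(1)=1$.

Take $\Delta<\tau(w_0)$. A part $T$ of diameter at most $\Delta$ lies in a Hamming ball of radius less than $k/4$, so $|T|\le2^{0.82k}$. By the edge-isoperimetric inequality of the cube, $T$ contains at most $\frac12|T|\log_2|T|\le0.41k|T|$ edges. So every such partition separates at least a $0.18$ fraction of the $k2^{k-1}$ edges. Averaging (1) over the edges gives $\mathrm{SEP}\ge0.18\,\tau(w_0)$. Since $s_X(w_0)=\Omega(s_X(1+\log n))$, it remains to arrange that $\tau(w_0)=\Omega(s_X(w_0))$.

For $\ell_G$, which includes $\ell_p\subset L_p$ with $p\le2$, repeat each bit $b$ times and multiply by $G^{-1}(1/b)$. Then $\tau(w)=G^{-1}(1/b)/G^{-1}(1/(bw))$. For $0<s\le1$ and $b=\lceil1/s\rceil$, we have $s/2\le1/b\le s$. By concavity,
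$$\tau(w_0)\ge\frac{G^{-1}(s)}{2G^{-1}(s/w_0)}.$$
A suitable $s$ gives $\tau(w_0)\ge\varphi_G(w_0)/4$.

For $p>2$, map $z$ to $\sum_iz_i\xi_i\in L_p$, where the $\xi_i$ are independent uniform signs. Then $\tau(w)=\|\xi_1+\dots+\xi_w\|_p$ is nondecreasing. It is $\Omega(\min\{w,\sqrt{pw}\})$ with a universal constant (Hitczenko, 1993). ∎

## K. Proof of Theorem 12

**One scale.** For $k\in\mathbb Z$, let $\Delta_k=2^k$ and $U_k=\{x\in M:\rho(x,D)\le\eta\Delta_k/4\}$. In case 1, let $N_k$ be a maximal subset of $D$ with pairwise distances greater than $\eta\Delta_k/2$. In case 2, let $N_k=D$. In both cases $N_k$ has finitely many points in each ball, and $\rho(x,N_k)<\eta\Delta_k$ on $U_k$. Let $\sigma_k(x)=\sigma(x,\Delta_k)$, computed with $N_k$.

Apply Theorem 9 to a finite set $U\subset U_k$. Label each part of $P_0$ by a point of $N_k$ within $\eta\Delta_k$ of the part. The law $\nu_x$ of the label of $x$ is supported on the finite set $N_k\cap B(x,2\Delta_k)$, and
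$$\|\nu_x-\nu_y\|_1\le\frac{10}{\eta}\,\sigma_k(x)\,\frac{\rho(x,y)}{\Delta_k}.$$
These are closed conditions on a product of compact simplices, and each involves only two points. By Tychonoff's theorem, they can be met on all of $U_k$ at once.

Let $F_k(x)=\sum_c\nu_x(c)f(c)$. For $x,y\in U_k$ and $z\in D$,
$$\|F_k(x)-f(z)\|\le2\Delta_k+\rho(x,z),\tag{4}$$
$$\|F_k(x)-F_k(y)\|\le\frac{60}{\eta}\sigma_k(x)\rho(x,y)\quad\text{if }\rho(x,y)\le\Delta_k.\tag{5}$$
For (5), note that the union of the two supports has diameter at most $6\Delta_k$.

**Averaging over scales.** Fix an integer $J\ge1$. On the closure of $D$, define $F$ by extending $f$ continuously. Elsewhere let $t(x)=\log_2(4\rho(x,D)/\eta)$, so that $x\in U_k$ exactly when $k\ge t(x)$. Put
$$\alpha_k(x)=\frac1J\,\mathrm{length}\big([k-1,k]\cap[t(x)+1,\,t(x)+1+J]\big),\qquad F(x)=\sum_k\alpha_k(x)F_k(x).$$
The weights sum to 1 and are at most $1/J$. If $\alpha_k(x)>0$, then $t(x)+1<k<t(x)+2+J$, so $\Delta_k\le2^{J+4}\rho(x,D)/\eta$. By (4),
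$$\|F(x)-f(z)\|\le2^{J+5}\rho(x,D)/\eta+\rho(x,z)\qquad(x\in M,\ z\in D).\tag{6}$$

Take $x,y\in M$ with $r=\rho(x,D)\ge\rho(y,D)$. If $\rho(x,y)\ge r/2$, apply (6) to both points with the same $z$, and let $\rho(x,z)\to r$. This gives $\|F(x)-F(y)\|=O_\varepsilon(2^J)\rho(x,y)$.

Now suppose that $\rho(x,y)<r/2$. Then $t(x)-1<t(y)\le t(x)$ and $t(x)-t(y)\le3\rho(x,y)/r$. Hence
$$\sum_k|\alpha_k(x)-\alpha_k(y)|\le6\rho(x,y)/r.$$
Every $k$ with positive weight at $x$ or $y$ satisfies $t(x)<k<t(x)+2+J$. So $x,y\in U_k$ and $\rho(x,y)\le\Delta_k\le2^{J+4}r/\eta$. Choose $z\in D$ with $\rho(y,z)\le2r$, and write
$$F(x)-F(y)=\sum_k\alpha_k(x)\big(F_k(x)-F_k(y)\big)+\sum_k\big(\alpha_k(x)-\alpha_k(y)\big)\big(F_k(y)-f(z)\big).$$
Using (5) for the first sum and (4) for the second, we conclude that
$$\mathrm{Lip}(F)=O_\varepsilon\Big(2^J+\sup_x\sum_k\alpha_k(x)\sigma_k(x)\Big).$$

**Choice of $J$.** In case 1, take $J=1$ and apply Lemma 10(1).

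In case 2, expand $\sigma_k(x)=\sum_{j\ge1}2^{-j}S(g(x,2^{j+k}))$. For each fixed $j$, apply Lemma 10(2) to the radii $2^{j+k}$, where $k$ runs over the $J+1$ smallest integers above $t(x)+1$. Since $\alpha_k\le1/J$, we get
$$\sum_k\alpha_k(x)\sigma_k(x)=O_\varepsilon\Big(S\big(1+\tfrac{\log n}{J}\big)\Big).$$
Take $J=\lceil(\log\log n)/4\rceil$. Then $2^J\le2(\log n)^{1/4}=O(S(\log n/\log\log n))$, because $S(h)\ge\sqrt h$. ∎

## L. Proof of Theorem 13

Apply Theorem 9 with $N=U$, taking $\Delta$ to be the largest power of two strictly below the smallest distance. Then $P_0$ consists of singletons and $P_L=\{U\}$.

For $x\ne y$, let $T(x,y)=2^j\Delta$, where $j$ is least such that $P_j$ does not separate them. The partitions are nested, so $T$ is an ultrametric, and $T\ge\rho$. By Theorem 9,
$$\mathbf E\,T(x,y)\le\frac5\eta\,\rho(x,y)\sum_{j=1}^LS\big(g(x,2^j\Delta)\big).$$
Lemma 10(2) completes the proof. ∎
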